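# Exact spin-stripe ground states of a binary dipolar condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gross-Pitaevskii energy of a quasi-two-dimensional balanced binary condensate with antiparallel dipoles. Whenever the mixture is immiscible at short wavelengths, we prove that at sufficiently high density its ground state is exactly a periodic spin stripe. The comparison includes all planar wavefunctions in periodic boxes of any size and shape. The stripe is unique up to rigid motions and phases, has an exact nonsymmorphic symmetry, and has real Bogoliubov frequencies at all wavevectors. We obtain its period and energy asymptotically. We also show that, at any density, two macroscopic domains with unequal magnetizations cannot form a ground state.

## I. Introduction

Dipolar Bose-Einstein condensates can form supersolids [1], and competing stripe and triangular orders have recently been observed [2]. Dipolar mixtures are also available [3]. In a mixture, immiscibility produces patterns already at the meanfield level [4].

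Lee, Baillie and Blakie [5] calculated the phase diagram of a planar binary dipolar condensate. They found spin stripes by minimizing numerically in a one-dimensional unit cell, and located a small triangular region. For balanced components they inferred a nonsymmorphic symmetry from the numerical profiles. At strong interspecies repulsion they identified a region with two macroscopic domains.

Showing that stripes beat *every* planar pattern is a crystallization problem. For positive-density Gross-Pitaevskii theory, rigorous work has established broken translational symmetry but not periodicity [6]. For scalar models with diffuse walls, periodicity is known in one dimension [7] and for anisotropic energies [8]. For isotropic energies with sharp walls, Daneri and Runa treated rapidly decaying interactions near a critical coupling [9], and Reggiani recently solved the Coulomb and Yukawa cases [10].

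Reggiani's theorems are the closest earlier results. They give the leading energy of the condensate as its walls become thin, but they do not identify its minimizers at nonzero wall width. Gently bent stripes cost arbitrarily little energy per area, so even a small correction could favor them.

Here we prove exact optimality for the two-component dipolar functional, retaining the wall width, the compressibility and the full dipolar kernel. We approximate the spin pattern by a Lipschitz function and cut the plane into segments along its gradient. This needle decomposition is due to Klartag [11] and builds on transport theory [12]. Transport rays have also been used for pattern energies that contain a transport distance [13], and trial potentials depending on a distance function go back to Pólya [14].

The paper is organized as follows. Section II sets up the energy and constructs a periodic candidate. Section III states the results and treats the two-domain state. Section IV proves that the candidate is the ground state, and Sec. V concludes.

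## II. Formalism

### A. Meanfield energy

We use the model of Ref. [5] with $\hbar=M=l_z=1$. The wavefunctions $\Psi_1,\Psi_2$ are defined on an arbitrary flat two-dimensional torus, and $\langle\cdot\rangle$ denotes the area average. With $n_i=|\Psi_i|^2$, the energy per area is

$$E=\Big\langle \tfrac12\sum_i|\nabla\Psi_i|^2+\tfrac12\sum_{ij}n_iU_{ij}n_j\Big\rangle .\tag{1}$$

The operator $U_{ij}$ has the Fourier multiplier

$$U_{ij}(k)=g_{ij}+b_ib_j\big[2-3G_0(k/\sqrt2)\big],\qquad G_0(x)=\sqrt\pi\,xe^{x^2}\operatorname{erfc}x,$$

where $g_{ij}=g^s_{ij}/\sqrt{2\pi}$ and $b_ib_j=g^{dd}_{ij}/\sqrt{2\pi}$. We will use

$$1-G_0(k/\sqrt2)=\int\frac{dk_z}{\sqrt{2\pi}}\,\frac{k_z^2e^{-k_z^2/2}}{k_z^2+k^2}.\tag{2}$$

### B. Balanced regime

For balanced antiparallel components, $g_{11}=g_{22}=g$, $g_{12}=g\delta$ and $b_1=-b_2=\sqrt d$. We fix couplings with

$$0<d<g,\qquad \delta>1-2d/g .\tag{3}$$

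We first consider $\Omega=E-\mu\langle n_1+n_2\rangle$. Replacing $\Psi_i$ by $|\Psi_i|$ does not raise $\Omega$, so we write

$$\Psi_{1,2}=\sqrt{n_0/2}\,(p\pm q),\qquad n_0=\mu/(g-d),$$

with $\psi=(p,q)$ in the cone $p\ge|q|$. The spin density is $m=2pq$, and the local potential is

$$W=(p^2+q^2-1)^2+\gamma(p^2-q^2)^2,\qquad \gamma=\frac{g(\delta-1)+2d}{2(g-d)}>0 .$$

Its zeros in the cone are $e_\pm=(1,\pm1)/\sqrt2$. The wall tension $\sigma$ is the minimum of $\int_{\mathbb R}(|\psi'|^2+W)$ over profiles joining $e_-$ to $e_+$. Set

$$l^3=\frac{\sigma(g-d)}{4d\sqrt\mu},\qquad \epsilon=\frac1{l\sqrt\mu},\qquad\beta=\frac4{3\sigma}.$$

Measuring lengths in units of $l$ gives $\Omega=-\tfrac12\mu n_0+\tfrac32dn_0^2l^2\,\mathcal E$, where

$$\mathcal E=\beta\big\langle\epsilon|\nabla\psi|^2+W/\epsilon\big\rangle+\int\nu(d\lambda)\,\big\langle m(\lambda-\nabla^2)^{-1}m\big\rangle .\tag{4}$$

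By Eq. (2), $\nu$ is a probability distribution for $\lambda=l^2k_z^2$, with mean $\bar\lambda=3l^2$. Both $\epsilon$ and $\bar\lambda$ vanish as $\mu\to\infty$. The symbol $o(1)$ refers to this limit. Positive constants $c,C$ are independent of $\mu$ and of the torus.

### C. Domain wall

The existence and stability of walls are treated in Ref. [15]. We need the following version.

**Lemma 1.**

(i) There is a minimizing wall $h=(p_h,q_h)$ in the cone. Here $p_h$ is even and positive, while $q_h$ is odd and positive for $x>0$.

(ii) Let $\psi_j$ be cone-valued on intervals exhausting $\mathbb R$, with $q_j(0)=0$ and $\limsup\int(|\psi_j'|^2+W)\le\sigma$. Along a subsequence, $\sup|\psi_j-h|\to0$, up to the sign of $q_h$ on each half-line.

(iii) On any interval extending sufficiently far on both sides of $0$, a perturbation with $v_q(0)=0$ satisfies

$$\int\big[|v'|^2+\tfrac12v\cdot D^2W(h)v\big]\ge c\int\big(|v'|^2+|v|^2\big).$$

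*Proof.* Minimize on a half-line, subject only to $q(0)=0$. The energy is strictly convex in $(p^2,q^2)$, so there is a unique nonnegative minimizer. Replacing $(p,q)$ by their maximum and minimum preserves the energy, hence $p\ge q$. The equations $p''=(\partial W/\partial p^2)p$ and $q''=(\partial W/\partial q^2)q$, with $p'(0)=0$, give strict positivity. Every wall has a zero of $q$, so reflection proves (i), and the half-line minimum is $\sigma/2$.

In (ii), a locally uniform limit costs at least $\sigma/2$ on each half-line, and therefore minimizes on both. No energy remains in the tails, which must stay uniformly close to the wells.

For (iii), substitute $v=(p_hf_1,q_hf_2)$. The form becomes

$$\int\big[p_h^2f_1'^2+q_h^2f_2'^2+4(p_hv_p+q_hv_q)^2+4\gamma(p_hv_p-q_hv_q)^2\big],$$

plus end terms that are $o(1)\|v\|^2_{H^1}$ for long intervals, because $h'\to0$. It thus controls $\int v_p^2+\int_{|x|>r}v_q^2$ for any fixed $r>0$, up to these end terms. The form is also at least $\int(|v'|^2-C|v|^2)$, and $\int_{|x|<r}v_q^2\le r^2\int v_q'^2$. Choose $Cr^2<1/2$ and take a convex combination of the two bounds. ∎

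We also use the standard thin-wall theorem [16]. If cone-valued profiles have locally bounded $\int(\epsilon|\psi'|^2+W/\epsilon)$ as $\epsilon\to0$, a subsequence converges almost everywhere to $e_{S(t)}$. Here $S=\pm1$ has locally finitely many jumps, and each jump costs at least $\sigma$ in the limit.

### D. Periodic candidate

Minimize $\mathcal E$ over $L_0\in[\tfrac12,2]$ and over $4L_0$-periodic profiles $\psi(t)$ with $p$ even, $q$ odd and $\psi(2L_0-t)=\psi(t)$. The direct method gives a cone-valued minimizer $\psi_*$. The constraints are symmetries of $\mathcal E$, so $\psi_*$ solves the Gross-Pitaevskii equations.

Joining copies of $h$ at $L_0=1$ gives $\mathcal E\le1+o(1)$. Conversely, a limiting pattern $S$ has $N\in\{2,6,10,\dots\}$ jumps per period. Its nonlocal energy is $\langle\phi'^2\rangle$ with $-\phi''=S$, and a layer of width $w$ contributes at least $w^3/12$ to $\int\phi'^2$. Its total energy is therefore at least

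$$\frac2{3x}+\frac{x^2}3\ge1,\qquad x=\frac{2L_0}N .$$

Equality requires $x=1$. Hence $N=2$, $L_0\to1$, and each wall costs $\sigma+o(1)$.

We rescale lengths by $L_0$ and energy by $L_0^2$, keeping the same symbols. Equation (4) keeps its form, the period is exactly 4, and $\beta\sigma\to4/3$. The energy $\mathcal E_*$ of $\psi_*$ tends to 1. By Lemma 1, after possibly exchanging the components, $\psi_*(t)-h(t/\epsilon)\to0$ uniformly on $[-1,1]$.

Define

$$F_\lambda=(\lambda-\partial_t^2)^{-1}m_*,\quad \Phi=\int F_\lambda\,d\nu,\quad A=\int F_\lambda'^2\,d\nu,\quad B=\int\lambda F_\lambda^2\,d\nu,$$

and $V(\psi,t)=\beta W(\psi)/\epsilon+2m(\psi)\Phi(t)$. The stationary equation is

$$2\beta\epsilon\psi_*''=\nabla_\psi V(\psi_*,t).\tag{5}$$

Differentiation shows that $\beta\epsilon|\psi_*'|^2-V-A+B$ is constant. Stationarity with respect to the period gives

$$\beta\epsilon\langle|\psi_*'|^2\rangle=\langle A\rangle .\tag{6}$$

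Since $\langle m_*\Phi\rangle=\langle A+B\rangle$, the constant equals $-\mathcal E_*$. Consequently

$$\Theta(t):=\beta\epsilon|\psi_*'|^2+V(\psi_*,t)-A-B-\mathcal E_*=2\beta\epsilon|\psi_*'|^2-2A .\tag{7}$$

This function is even and has zero integral over $[-1,1]$.

We need two estimates. For $0<\pm t\le1$ and $k=0,1,2,3$,

$$|\partial_t^k(\psi_*-e_\pm)|\le C\big(\epsilon+\epsilon^{-k}e^{-c|t|/\epsilon}\big).\tag{8}$$

Uniformly on $[-1,1]$,

$$\Phi'=(1+o(1))(1-|t|),\qquad A=(1+o(1))(1-|t|)^2,\qquad B=o(1).\tag{9}$$

To obtain them, note first that the maximum principle on $[0,2]$ gives $|F_\lambda|\le C\min(1,1/\lambda)$. On $[C\epsilon,2-C\epsilon]$, the difference $z=\psi_*-e_+$ obeys $\epsilon^2z''=Hz+O(\epsilon)$, with a symmetric matrix $H\ge c$. The maximum principle for $|z|$ gives Eq. (8) for $k=0$.

The cases $k=1,2,3$ follow successively by differentiating Eq. (5). The boundary values are $O(\epsilon^{-k})$, and the sources are bounded using $\Phi''=-m_*+\int\lambda F_\lambda\,d\nu$. Finally, Eq. (9) follows from $F_\lambda'(t)=\int_{|t|}^1(m_*-\lambda F_\lambda)$ and $\bar\lambda\to0$.

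## III. Results for ground states and excitations

### A. Exact spin stripes

**Theorem.** Assume Eq. (3). There is a density $n_c$, depending only on $g,d,\delta$, such that for every $n>n_c$ there is a positive periodic pair $\Psi^{\rm s}_i(x)$, with period $L$ and mean densities $n$, having the following properties.

1. On every flat torus, every state with $\langle n_1\rangle=\langle n_2\rangle=n$ satisfies $E[\Psi]\ge E[\Psi^{\rm s}]$.
2. Equality holds only if $\Psi$ is $\Psi^{\rm s}$ up to a rigid motion and two constant phases.
3. The nonsymmorphic symmetry $\Psi^{\rm s}_1(x)=\Psi^{\rm s}_2(x+L/2)$ holds.
4. As $n\to\infty$,

$$L\sim\Big(\frac{16\sigma}d\Big)^{1/3}\Big(\frac{g-d}{2n}\Big)^{1/6},\qquad E[\Psi^{\rm s}]-2(g-d)n^2\sim\tfrac38\,dn^2L^2 .\tag{10}$$

The proof is in Sec. IV. The stripes are thus the only ground states of any commensurate box. Slightly dilating them to fit a large square shows that $E[\Psi^{\rm s}]$ is also the exact energy density in the thermodynamic limit.

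The condition on $\delta$ is sharp. For $-1<\delta\le1-2d/g$, both $U_{11}\pm U_{12}$ are nonnegative at all $k$, so the uniform state is the ground state at every density.

### B. Excitations

The proof shows that $\Psi^{\rm s}$ minimizes $\Omega$ on every commensurate torus. Its Hessian $\mathsf H$ is therefore nonnegative at all Bloch wavevectors, first on a dense set and then by continuity.

The Bogoliubov equation has the form $\mathsf H\mathbf w=\omega\Sigma\mathbf w$, with $\Sigma=\mathrm{diag}(1,1,-1,-1)$. A nonreal $\omega$ would force $\mathbf w^\dagger\mathsf H\mathbf w=0$, hence $\mathsf H\mathbf w=0$ and $\omega=0$. All frequencies are therefore real, in every direction of propagation.

### C. Absence of the two-domain phase

The next result holds for unbalanced dipoles and at any density. Its mechanism, a logarithmic dipolar contribution to the wall energy, is familiar from other planar systems [17].

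Let $u_i=g_{ii}+2b_i^2>0$. In the two-domain state, component $i$ occupies the area fraction $\varphi_i=\sqrt{u_i}/(\sqrt{u_1}+\sqrt{u_2})$ at density $n/\varphi_i$. The energy per area is $E_{\rm LD}=n^2(\sqrt{u_1}+\sqrt{u_2})^2/2$.

**Proposition.** If $b_1/\sqrt{u_1}\ne b_2/\sqrt{u_2}$, stripes of finite period with the same mean densities have energy below $E_{\rm LD}$, for every $g_{12}$.

*Proof.* Divide a large period $\Lambda$ into pure layers of widths $\varphi_i\Lambda$. Bring each wavefunction to zero within unit distance of its layer edges, using a fixed profile that conserves particle number. The kinetic term and the $U_{ij}(0)$ terms give $E_{\rm LD}+O(1/\Lambda)$.

The remaining energy is $-\tfrac32\sum_jG_0(|k_j|/\sqrt2)|\mathcal M_j|^2$. Here $k_j=2\pi j/\Lambda$, and $\mathcal M_j$ are the Fourier coefficients of $b_1n_1+b_2n_2$:

$$|\mathcal M_j|=n\Big|\frac{b_1}{\varphi_1}-\frac{b_2}{\varphi_2}\Big|\frac{|\sin\pi j\varphi_1|}{\pi|j|}+O(1/\Lambda).$$

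Keep only $0<k_j\le1$, where $G_0(k_j/\sqrt2)\ge ck_j$. Since $\sum_{j\le N}\sin^2(\pi j\varphi_1)/j=\tfrac12\ln N+O(1)$,

$$E\le E_{\rm LD}-(c_1\ln\Lambda-c_2)/\Lambda,$$

with $c_1>0$ and $c_2$ independent of $\Lambda$. Taking $\Lambda$ large proves the claim. ∎

For $g_{11}=g_{22}>0$ the only exception is $b_1=b_2$. In the infinite plane, the two-domain region of Ref. [5] is therefore confined to the line of identical dipoles.

## IV. Global optimality

Let $\psi$ be a cone-valued minimizer of $\mathcal E$ on a torus. It exists by coercivity and is $C^1$ by elliptic regularity. We show that $\mathcal E[\psi]\ge\mathcal E_*$ for large $\mu$.

### A. Decomposition into needles

Write $\operatorname{clip}x=\max(-1,\min(1,x))$ and $\tau=\operatorname{clip}(2q)$. Let $X$ minimize $\langle(\tau-X)^2\rangle$ among 1-Lipschitz functions. Clipping shows that $|X|\le1$. By convexity, $f=\tau-X$ has zero mean, and $X$ maximizes $\langle fY\rangle$ among 1-Lipschitz functions $Y$.

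For such a pair $(f,X)$, Theorems 1.4 and 1.5 of Ref. [11] give the following decomposition.

- The torus splits into a set where $f=0$ almost everywhere and a family of disjoint open straight segments, the needles.
- On a needle, $\nabla X$ is the unit tangent, so $t=X\in(a,b)\subset[-1,1]$ is an arclength coordinate.
- Area on the union of the needles is a superposition of measures $J(t)\,dt$, with $J$ smooth and positive. On almost every needle, $\int_a^bJf\,dt=0$.

We need two further properties. First, $J$ is affine. In the ray coordinates of Ref. [12], the needles are covered by countably many families $\mathbf x(\theta)+t\,\mathbf n(\theta)$ with Lipschitz $\mathbf x$ and $\mathbf n$. The Jacobian $\det(\mathbf x'+t\mathbf n',\mathbf n)$ is affine in $t$.

Second, $T(t)=\int_t^bJf$ is nonnegative on almost every needle. By Kantorovich duality, an optimal plan carries the positive part of $f$ to its negative part along needles, toward smaller $X$. The integral of $f$ over the portion $X>t$ of any measurable family of needles is therefore nonnegative.

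For a 1-Lipschitz function $Y(t)$, it follows that $\int J(\tau-t)(Y-t)=\int T(Y'-1)\le0$. Hence

$$\int_a^bJ(\tau-t)^2\le\int_a^bJ(\tau-Y)^2\quad\text{for all 1-Lipschitz }Y.\tag{11}$$

Taking $Y=t+\text{const}$ shows that Eq. (11) contains the balance condition $\int J(\tau-t)=0$.

### B. Local lower bound

Choose a smooth even cutoff $\chi$, equal to 0 for $|t|\le\frac12$ and to 1 for $|t|\ge\frac34$. Define

$$\vartheta=\chi\,\beta\epsilon\,\psi_*'/\Phi',\qquad \eta=\vartheta(X)\cdot[\psi-\psi_*(X)] .$$

Both $\psi_*'$ and $\Phi'$ vanish at $t=\pm1$. By Eqs. (8) and (9), $\vartheta$ extends there and $|\vartheta|+|\vartheta'|\le C\epsilon^2$. The correction $\eta$ will cancel the boundary terms caused by the residual density gradient at the needle ends.

Insert $\phi=F_\lambda(X)+\eta$ into

$$\langle m(\lambda-\nabla^2)^{-1}m\rangle\ge\langle2m\phi-|\nabla\phi|^2-\lambda\phi^2\rangle\tag{12}$$

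and integrate over $\nu$. This gives $\mathcal E-\mathcal E_*\ge\langle\mathcal L\rangle$, with

$$\begin{aligned}\mathcal L={}&\beta\epsilon|\nabla\psi|^2+V(\psi,X)-A|\nabla X|^2-B-\mathcal E_*\\&+2(m-m_*-\Phi'')\eta-2\Phi'\nabla X\cdot\nabla\eta-|\nabla\eta|^2-\bar\lambda\eta^2 .\end{aligned}\tag{13}$$

All reference functions are evaluated at $X$. On a needle, transverse derivatives contribute $\beta\epsilon|\partial_\perp\psi|^2-|\vartheta\cdot\partial_\perp\psi|^2\ge0$. Dropping them leaves a one-dimensional density $\mathcal L_1(t,\psi,\psi')$. The bounds on $\vartheta$ and the quartic growth of $W$ give

$$\mathcal L_1\ge(1-C\epsilon)\beta\big(\epsilon|\psi'|^2+W/\epsilon\big)+2m\Phi-A-B-\mathcal E_*-C\epsilon .\tag{14}$$

The analogous bound holds for $\mathcal L$.

We also need an exact expansion about a displaced wall. Let $\zeta$ be a smooth even cutoff, equal to 1 for $|t|\le\frac14$ and to 0 for $|t|\ge\frac12$. For small $s$, put

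$$\tilde t=t-s\zeta(t),\qquad\psi_s(t)=\psi_*(\tilde t),\qquad v=\psi-\psi_s .$$

Since $\Phi'\eta=\chi\beta\epsilon\,\psi_s'\cdot v$, we have

$$\mathcal L_1=\Theta+D_s+R_s\cdot v+2\beta\epsilon\big[(1-\chi)\psi_s'\cdot v\big]'+Q_s,\tag{15}$$

where

$$\begin{aligned}D_s&=\beta\epsilon\big(|\psi_s'|^2-|\psi_*'|^2\big)+V(\psi_s,t)-V(\psi_*,t),\\R_s&=\nabla_\psi V(\psi_s,t)-2\beta\epsilon\psi_s'',\\Q_s&=\beta\epsilon|v'|^2+V(\psi,t)-V(\psi_s,t)-\nabla_\psi V(\psi_s,t)\cdot v\\&\quad+2(m-m_*)\eta-\eta'^2-\bar\lambda\eta^2 .\end{aligned}$$

Note that $D_0=0$ and $R_0=0$.

Fix small balls $\mathcal B_\pm$ about $e_\pm$ on which $\tau=\pm1$ and $D^2W\ge c$. If $\psi\in\mathcal B_\pm$ and $\pm t\ge\frac34$, then

$$\mathcal L_1=\Theta+Q_0,\qquad Q_0\ge c\big(\epsilon|v'|^2+|v|^2/\epsilon\big).\tag{16}$$

Off the needles, $X=\tau$ almost everywhere. If $\psi$ lies in neither ball, Eq. (14) gives $\mathcal L>0$. If $\psi\in\mathcal B_\pm$, then $X=\pm1$ and $\nabla X=0$ almost everywhere. At $t=\pm1$ we have $\Theta=0$ and $\Phi''\vartheta=\beta\epsilon\psi_*''$. By Eq. (5), the terms of Eq. (13) linear in $\psi-\psi_*(\pm1)$ then cancel, leaving

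$$\mathcal L\ge c\,|\psi-\psi_*(\pm1)|^2/\epsilon .\tag{17}$$

It remains to treat the needles.

### C. Sharp walls

**Lemma 2.** Let $J$ be affine and positive on $(a,b)\subset[-1,1]$. Suppose that $S=\pm1$ has locally finitely many jumps $t_i$ and satisfies Eq. (11) in place of $\tau$. Then

$$\int_a^bJ(S-t)^2\le\tfrac23\sum_iJ(t_i).$$

Equality requires constant $J$, $[a,b]=[-1,1]$ and $S=\operatorname{sgn}t$.

*Proof.* First consider a single step $S_i$ at $t_i$. By reflection and a change of sign, we may take $S_i=\operatorname{sgn}(t-t_i)$ and $J=J(t_i)[1+\kappa(t-t_i)]$ with $\kappa\ge0$. For $0\le\alpha\le1$, the ramp $Y_i=\operatorname{clip}(t-t_i+\alpha)$ satisfies $\int J(S_i-Y_i)^2\le J(t_i)P$, where

$$P=\int_0^{1-\alpha}(1-\alpha-x)^2(1+\kappa x)\,dx+\int_0^{1+\alpha}(1+\alpha-x)^2(1-\kappa x)_+\,dx .$$

For $\kappa\le1$ we have $P=2/3$ and $\partial_\alpha P=-2\kappa/3$ at $\alpha=0$. For $\kappa>1$, set $r=1/\kappa$ and $\alpha=1-r$. Then

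$$P=2r-\tfrac83r^2+\tfrac43r^3=\tfrac23-\tfrac23(1-r)(1-2r+2r^2)<\tfrac23 .$$

Thus some ramp has $P\le2/3$, strictly if $\kappa\neq0$.

For each interval on which $S=1$, take the minimum of the ramps belonging to its jumps. Let $Y$ be the supremum of these minima, or $Y=S$ if there are no jumps. Then $Y$ is 1-Lipschitz, and

$$(S-Y)^2\le\sup_i(S_i-Y_i)^2 .$$

Where $S=1$, this follows from the ramps of the interval containing $t$. Where $S=-1$, each positive interval has a jump with $S_i(t)=-1$, and the ramp of that jump bounds the corresponding minimum. Equation (11) now gives the inequality.

Equality requires at least one jump. It also requires $\kappa=0$ and $[t_i-1,t_i+1]\subset[a,b]$ for every jump. There is then a single jump, at 0, and $[a,b]=[-1,1]$. Direct evaluation excludes $S=-\operatorname{sgn}t$. ∎

### D. Walls of finite width

**Lemma 3.** For large $\mu$, let $J$ be affine and positive on $(a,b)\subset[-1,1]$, and let the cone-valued profile $\psi\in C^1[a,b]$ satisfy Eq. (11). Then

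$$I:=\int_a^bJ\mathcal L_1\,dt\ge0 .$$

Equality requires constant $J$, $[a,b]=[-1,1]$ and $\psi=\psi_*$.

*Proof.* Otherwise there is a sequence with $\mu\to\infty$ and $I\le0$, none of whose members has the stated form. We normalize $\max J=1$ and pass to subsequences as needed.

*Step 1: the needles are not short.* Pointwise,

$$\mathcal L_1\ge c|\tau'|-C(\tau-t)^2 .\tag{18}$$

Outside $\mathcal B_\pm$ this follows from Eq. (14). Inside $\mathcal B_\pm$ we have $\tau'=0$. If $\pm t\ge\frac34$, Eqs. (7), (9) and (16) give $\mathcal L_1\ge-3(\tau-t)^2$. For the remaining $t$, we have $(\tau-t)^2\ge1/16$ and $\mathcal L_1\ge-C$.

In Eq. (11), let $Y$ be the constant value of $\tau$ at the end where $J$ is largest. Since $J$ is monotone, $J|\tau-Y|\le\int J|\tau'|$. Therefore

$$\int J(\tau-t)^2\le2(b-a)\int J|\tau'| .$$

In particular $\tau$ cannot be constant. Equation (18) and $I\le0$ now imply $b-a\ge c$.

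*Step 2: the needles approach the ideal one.* By Eq. (14), the weighted local energy is bounded. We may therefore assume that $a$, $b$ and $J$ converge, and that $\tau$ and $m$ converge in $L^1(J\,dt)$ to a pattern $S=\pm1$. Equation (11) passes to the limit.

By Eq. (9), the terms $2m\Phi-A-B-\mathcal E_*$ tend to

$$S(2t-t|t|)-(1-|t|)^2-1 .$$

This equals $-2(1-|t|)^2$ where $St>0$ and $-2$ where $St<0$, so it is at least $-2(S-t)^2$. Thus

$$0\ge\liminf I\ge\tfrac43\sum_iJ(t_i)-2\int J(S-t)^2\ge0,$$

by Lemma 2. Equality holds throughout. Hence $a\to-1$, $b\to1$, $J\to1$ and $S=\operatorname{sgn}t$, and the local energy $\int(\epsilon|\psi'|^2+W/\epsilon)$ tends to $\sigma$.

Renormalize so that $J=1+\kappa t$, and set $\xi=\max(1-b,1+a)$. Both $\kappa$ and $\xi$ tend to zero. Choose a zero $s\to0$ of $q$. By Lemma 1(ii), $v=\psi-\psi_s$ tends to zero uniformly, and $v_q(s)=0$.

*Step 3: expansion of the energy.* Put $\|v\|^2=\int_a^b(\epsilon|v'|^2+|v|^2/\epsilon)$. We integrate each term of Eq. (15) against $J$.

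Since $\Theta$ is even with zero mean, $\int_{-1}^1J\Theta=0$. Near the ends, Eqs. (7)–(9) give $\Theta=-(2+o(1))(1-|t|)^2$. Hence

$$\int_a^bJ\Theta\ge\tfrac12\xi^3 .\tag{19}$$

We have $\psi_s(t)=h((t-s)/\epsilon)+o(1)$ uniformly. Taylor expansion and Lemma 1(iii) therefore give

$$\int JQ_s\ge c\|v\|^2 .\tag{20}$$

The terms containing $\Phi$ or $\eta$ contribute only $o(1)\|v\|^2$ here.

By Eqs. (5) and (8),

$$R_s=2[\Phi(t)-\Phi(\tilde t)]\,\nabla m(\psi_s)+O(\epsilon^2s)=O(s).\tag{21}$$

The total derivative in Eq. (15) gives no end terms, because $\chi=1$ near $a$ and $b$. It integrates to $-2\beta\epsilon\kappa\int(1-\chi)\psi_s'\cdot v$. Since $\int|\psi_s'|^2\le C/\epsilon$, the two terms linear in $v$ are together bounded in magnitude by

$$C\sqrt\epsilon\,(|s|+|\kappa|)\,\|v\| .\tag{22}$$

For $G(s)=\int JD_s$, we have $G(0)=0$ and

$$G'(s)=\int\big(2\beta\epsilon\kappa\,\psi_s'-JR_s\big)\cdot\zeta\,\psi_*'(\tilde t)\,dt .$$

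By Eqs. (6), (8) and (9), the first term is $(\frac43+o(1))\kappa$. The function $m_*'$ is bounded in $L^1$ and concentrates at 0 with integral tending to 2. By Eq. (21), the second term is therefore $-(4+o(1))s$. These estimates hold uniformly for displacements between 0 and $s$, so

$$G=\tfrac43\kappa s-2s^2+o(\kappa^2+s^2).\tag{23}$$

*Step 4: the balance condition fixes the displacement.* Both $\tau(\psi)$ and $\tau(\psi_s)$ equal $\operatorname{sgn}(t-s)$ for $|t-s|\ge C\epsilon$. We make three replacements in $\int_a^bJ(\tau-t)=0$.

- Replacing $\tau(\psi)$ by $\tau(\psi_s)$ costs $O(\epsilon\|v\|)$.
- Replacing $\tau(\psi_s)$ by $\operatorname{sgn}(t-s)$ costs $O(\kappa\epsilon^2)$, because their difference is odd about $s$.
- Extending the interval to $[-1,1]$ costs $O(\xi^2)$.

Since

$$\int_{-1}^1(1+\kappa t)[\operatorname{sgn}(t-s)-t]\,dt=\frac\kappa3-2s-\kappa s^2,$$

we obtain

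$$s=\frac\kappa6+o(\kappa)+O\big(\xi^2+\epsilon\|v\|\big).$$

Equation (23) then becomes $G=\kappa^2/6+o(\kappa^2+\xi^3+\|v\|^2)$. Here we used $|\kappa|\xi^2\le\sqrt\xi\,(\kappa^2+\xi^3)$. Combining this with Eqs. (19), (20) and (22) gives

$$I\ge c\big(\kappa^2+\xi^3+\|v\|^2\big).$$

Thus $I\le0$ forces $\kappa=\xi=0$ and $v=0$, and then $s=0$. This contradicts the choice of the sequence. ∎

### E. Uniqueness and fixed density

Lemma 3 and the bounds off the needles prove $\mathcal E\ge\mathcal E_*$. The threshold on $\mu$ does not depend on the torus.

Suppose that equality holds. Lemma 3 and Eq. (17) give $\psi=\psi_*(X)$, so $\eta=0$. Equality in Eq. (12) gives $(\lambda-\nabla^2)F_\lambda(X)=m_*(X)$ for $\nu$-almost every $\lambda$. Integrating over $\nu$,

$$\nabla^2[\Phi(X)]=\Phi''(X).$$

The right side is Lipschitz, so $\Phi(X)$ is $C^2$. Its Laplacian vanishes almost everywhere on the level sets $X=\pm1$, whereas $\Phi''(\pm1)\ne0$. These sets therefore have zero area.

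On the open set $|X|<1$ we have $\Phi'(X)>0$. There $X$ is $C^2$, $|\nabla X|=1$ and $\nabla^2X=0$. The identity $|D^2X|^2=\frac12\nabla^2|\nabla X|^2=0$ shows that $X$ is locally affine.

After lifting to the plane, each component of this set is a straight strip of width 2. Disjoint strips are parallel, and they must adjoin because their complement has zero area. Hence $X$ is a triangle wave and $\psi$ is a rigid image of $\psi_*$.

Each component of the stripe is a nonzero, nonnegative solution of a linear second-order equation, and so is strictly positive. Any complex minimizer with these moduli has constant phases, since a phase gradient would raise the energy. The two reflection symmetries imposed in Sec. II D combine to give property 3.

Finally, let $n(\mu)$ be the mean density of either component. It is continuous for large $\mu$. Indeed, the cell minimizers of Sec. II D form a compact family as $\mu$ varies in a bounded interval, their limits are cell minimizers, and we have just shown that these are unique up to rigid motions.

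Equation (8) gives $2n(\mu)=n_0[1+O(\epsilon)]\to\infty$. Every sufficiently large density is therefore attained. At that density, $E=\Omega+2\mu n$ yields properties 1 and 2. Undoing the scaling, with $L\sim4l$ and $\mathcal E_*\to1$, yields Eq. (10). This proves the theorem. ∎

## V. Conclusions

At high density, the spin stripe of a balanced antiparallel mixture is the exact ground state of the quasi-two-dimensional Gross-Pitaevskii energy throughout the range $\delta>1-2d/g$. Its one-dimensional form, periodicity, nonsymmorphic symmetry and spectral stability all follow without an ansatz for the competing states. We have also excluded the two-domain state at every density, unless the magnetizations of the domains match.

The stripe theorem has limitations. The threshold $n_c$ comes from a compactness argument and is not explicit, so we do not claim to cover the particular density simulated in Ref. [5]. The walls in our regime are thin compared with $l_z$, so the frozen axial profile is an assumption of the model and is not justified there by tight confinement. Exact stripe optimality for unequal dipoles or for periods much larger than $l_z$ is not established here, and we do not address the quench dynamics.
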